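\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\Av}{\mathbf{Av}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\EProof}{\hfill$\blacksquare$}
\title{\bf\large THE OPTIMAL RATE OF HECKE QUANTUM UNIQUE ERGODICITY}
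\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
Abstract. We determine the rate of Hecke quantum unique ergodicity on the
$2g$-dimensional torus for every value $\hbar=1/N$, for maps with irreducible
characteristic polynomial. The rate is $(c(N)/N)^{g/2}N^{o(1)}$, where $c(N)^3$
is the largest cube dividing $N$. Its exact maximal order is
$N^{-g/3}(\log\log N)^{\theta}$, with $\theta$ explicit. For $g=1$ and $N$ prime
we find the best constant, by proving the Kurlberg--Rudnick distribution
conjecture.

\medskip
R\'esum\'e. Nous d\'eterminons la vitesse d'\'equir\'epartition des \'etats de
Hecke sur le tore de dimension $2g$ pour tout $\hbar=1/N$. Pour $g=1$ et $N$
premier, nous obtenons la constante optimale et la loi limite conjectur\'ee par
Kurlberg et Rudnick.
\end{quote}

\section{Introduction}

\head{The rate problem.} The Hannay--Berry model \cite{HB} quantizes a linear
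automorphism of the torus for each $\hbar=1/N$. Kurlberg and Rudnick \cite{KR1}
showed that, in dimension two, the matrix coefficients of Hecke eigenvectors
approach the classical mean at the rate $N^{-1/4+\epsilon}$. They predicted the
exponent $1/2$. For prime $N$ this is the theorem of Gurevich and Hadani
\cite{GH}; split primes had been treated in \cite{DGI}. In dimension $2g$, for
an irreducible characteristic polynomial, Kelmer \cite{Ke1} obtained the
exponent $g/4$ for all $N$ and $g/2$ for primes.

\head{Composite moduli.} Kelmer \cite{Ke2} found coefficients of size
$N^{-1/3}$ when $g=1$ and $N=p^3$, so the prediction fails in general. To our
knowledge, $g/4$ has remained the best exponent valid for all $N$. Along powers
of a fixed split prime, with $g=1$, Bhakta and Shparlinski \cite{BS1,BS2} obtain
the exponent $1/4$ for all eigenvectors.

\head{Results.} Theorem \ref{main} extends the theorem of \cite{GH} to all $N$
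and $g$, with matching lower bounds. The exponent is $g/2$ for cube-free $N$,
and the best exponent valid for all $N$ is $g/3$. Corollary \ref{all} replaces
the exponent $1/4$ of \cite{BS1,BS2} by the optimal $1/3$. In the setting of
\cite{GH} itself, Theorem \ref{dist} turns the bound $C_f/\sqrt p$ into an
asymptotic formula and proves the distribution conjecture of \cite{KR2}, where
the second and fourth moments were computed.

\head{Methods and their origins.} The work closest to Theorem \ref{main} is
\cite{Ke2}, which evaluates the coefficients as exponential sums when $g=1$, the
prime is good and the Hecke character has multiplicity one. We estimate operator
norms instead, which lets us treat multiplicities, ramified primes and the prime
$2$. The Hecke average turns out to be a $p$-adic oscillatory integral operator
with a fold. Over the reals, the exponents $1/2$ for non-degenerate phases and
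$1/3$ for folds are classical \cite{Ho,PS}. We borrow from that theory the
decomposition by distance to the fold, and the idea of a Knapp example.

Theorem \ref{dist} rests on the convolution theory of Gabber--Loeser \cite{GL}
and Katz \cite{Ka1}. Katz proved the Sato--Tate law for the relevant sums on a
split torus, and the geometric input that we use is his. We add the passage to
inert primes, with an error term uniform in $p$. (For equidistribution on general
commutative groups over extensions of a fixed finite field, see \cite{FFK}.)

\section{Classical Torus}

Let $\T=\mathbb R^{2g}/\Z^{2g}$. Its characters form the lattice
$\Lambda=\Z^g\times\Z^g$, with symplectic form
$\omega(\xi,\eta)=\xi_1\cdot\eta_2-\xi_2\cdot\eta_1$. Put
$\Lambda_p=\Lambda\otimes\Z_p$.

\head{Classical mechanical system.} Throughout, $A\in\Sp_{2g}(\Z)$ acts on
$\Lambda$ and has \emph{irreducible} characteristic polynomial. For $g=1$ every
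hyperbolic matrix qualifies. Put
\[
F=\Q[A+A^{-1}],\qquad X=A-A^{-1},\qquad D=X^2\in\OO_F .
\]
The field $F$ has degree $g$, and $\Q[A]=F\oplus FX$. Elements of $F$ are
self-adjoint for $\omega$, while $X$ is skew-adjoint. Define $Q(\xi)\in F$ by
$\omega(aX\xi,\xi)=2\Tr_{F/\Q}(aQ(\xi))$ for all $a\in F$. When $g=1$ this is
the integer $\omega(A\xi,\xi)$. For $\xi\ne0$ the map
$\iota(n)=(n_1X+n_2)\xi$ is a bijection $F^2\to\Lambda\otimes\Q$, and
\begin{equation}\label{form}
\omega(\iota m,\iota n)=2\Tr_{F/\Q}\big(Q(\xi)[m,n]\big),\qquad
[m,n]=m_1n_2-m_2n_1 .
\end{equation}
In particular $Q(\xi)\neq0$.

\head{Good primes.} Fix a positive multiple $d$ of
$6\operatorname{disc}(F)\Nm(D)$ such that $d\OO_F\subset\Z[A]$ and
$dQ(\Lambda)\subset\OO_F$. For $\xi\neq 0$ put
$M=M(\xi)=d\,|\Nm(dQ(\xi))|\ll|\xi|^{2g}$. We call $p$ \emph{good} for $\xi$ if
$p\nmid M$. Write $\OO_p=\OO_F\otimes\Z_p=\prod_{v|p}\OO_v$, and let $q_v$ be
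the size of the residue field at $v$. For $p\nmid d$, let $\varepsilon_v=\pm1$
be the quadratic character of $D$ in that field, and put
\[
E_p=\prod_{v|p}(1-\varepsilon_v/q_v)^{-1}.
\]

\head{The exponent $\theta$.} The eigenvalues of $A$ form $g$ pairs
$\{\alpha,\alpha^{-1}\}$. For $\sigma$ in the Galois group $G$ of their
splitting field, let $\varepsilon(\sigma)$ be the number of pairs fixed
pointwise by $\sigma$, minus the number of pairs whose two members it
interchanges. Set
\[
\theta=\frac1{|G|}\sum_{\sigma\in G}\max(\varepsilon(\sigma),0).
\]
Burnside's lemma gives $0<\theta\le1/2$. For $g=1$ we have $\theta=1/2$.

\section{Quantization of the Torus}

\head{The Weyl operators.} Let $N'=N$ for odd $N$ and $N'=2N$ for even $N$. The
root of unity $\tau=(-1)^Ne^{\pi i/N}$ has order $N'$. On
$\HH_N=L^2((\Z/N)^g)$ define
\begin{equation}\label{weyl}
\pi(\xi)\varphi(x)=\tau^{\xi_2\cdot(2x+\xi_1)}\varphi(x+\xi_1),
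\qquad\text{so that}\qquad
\pi(\xi)\pi(\eta)=\tau^{\omega(\xi,\eta)}\pi(\xi+\eta).
\end{equation}
The operator $\pi(\xi)$ depends only on $\xi$ modulo $N'$. It is the identity
for $\xi\in N\Lambda$ and has trace zero otherwise. For $f\in C^\infty(\T)$ put
$\pi(f)=\sum_\xi\hat f(\xi)\pi(\xi)$. The operators of \cite{KR1,KR2} differ
from these by the signs $(-1)^{N\xi_1\cdot\xi_2}$, which have no effect on our
estimates.

\head{Equivariance.} By the Stone--von Neumann theorem, for each
$B\in\Sp_{2g}(\Z/N')$ there is a unitary operator $\rho(B)$, unique up to a
scalar, with $\rho(B)\pi(\xi)\rho(B)^{-1}=\pi(B\xi)$. The quantum evolution is
$\rho(A)$.

\section{Hecke Quantum Unique Ergodicity}

For $p\nmid d$ let $T_p$ be the centralizer of $A$ in $\Sp_{2g}(\Z_p)$. For
$p\mid d$ let $T_p$ be any fixed open subgroup of that centralizer. Constants may
depend on $A$ and on these choices. The \emph{Hecke torus} $T_A(N)$ is the image
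of $\prod_pT_p$ modulo $N'$. Put
\[
\Av(f)=\frac1{|T_A(N)|}\sum_{B\in T_A(N)}\rho(B)\pi(f)\rho(B)^{-1},\qquad
\Delta_N(f)=\Big\|\Av(f)-\int_\T f\Big\| ,
\]
where $\|\cdot\|$ is the operator norm. The theorem of \cite{GH} says that
$\Delta_p(f)\le C_f/\sqrt p$ when $g=1$.

A \emph{Hecke eigenvector} is a unit vector $\varphi$ that is an eigenvector of
every $\rho(B)$, $B\in T_A(N)$. It satisfies
$|\langle\varphi|\pi(f)\varphi\rangle-\int f|\le\Delta_N(f)$. For small enough
$T_p$, $p\mid d$, the Hecke eigenfunctions of \cite{KR1,Ke1} are of this kind.
Conversely, suppose that the $\rho(B)$ commute, as they do for odd $N$. Then
$\Av(f)$ preserves their joint eigenspaces. The numerical radius of an operator
is at least half its norm, so some Hecke eigenvector deviates from $\int f$ by at
least $\Delta_N(f)/2$.

Let $c(N)^3$ be the largest cube dividing $N$, let $s(N)$ be the number of
distinct prime factors of $N$, and put
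\[
R(N)=\big(c(N)/N\big)^{g/2}.
\]

\begin{theorem}[Optimal rate]\label{main}
For every $f\in C^\infty(\T)$ there is a constant $C_f$ such that, for all
$N\geq1$,
\[
\Delta_N(f)\le C_f\,3^{gs(N)}R(N)
\qquad\text{and}\qquad
\Delta_N(f)\le C_f\,N^{-g/3}(\log\log3N)^{\theta}.
\]
For every character $\xi\neq0$ there is a constant $c_\xi>0$ such that:
\begin{enumerate}
\item $\Delta_N(\xi)\ge c_\xi\,2^{-gs(N)}R(N)$ for all odd $N$, and for all $N$
if $\xi\in2\Lambda$;
\item $\Delta_N(\xi)\ge c_\xi\,N^{-g/3}(\log\log 3N)^\theta$ for infinitely many
$N$ prime to $d$.
\end{enumerate}
\end{theorem}

\begin{corollary}[All eigenvectors]\label{all}
Let $g=1$, let $A$ be hyperbolic, and let $N$ run over the integers composed of
primes from a fixed finite non-empty set $\Sigma$. Then every unit eigenvector
$\varphi$ of $\rho(A)$ satisfies
$|\langle\varphi|\pi(f)\varphi\rangle-\int f|\ll_{f,\Sigma}N^{-1/3}$. The
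exponent is optimal.
\end{corollary}

\noindent\textbf{Proof.} The centralizer of $A$ in $\SL_2(\Z_p)$ has an open
subgroup isomorphic to $\Z_p$. Some power of $A$ lies in the product of these
subgroups over $p\in\Sigma$, and none of its coordinates is zero. By the Chinese
remainder theorem it topologically generates a product of open subgroups. Take
these as the $T_p$, enlarging $d$. Then $\varphi$ is a Hecke eigenvector, and
$3^{s(N)}R(N)\asymp_\Sigma N^{-1/3}$.

For optimality, take $0\ne\xi\in2\Lambda$ and let the $T_p$ be the full
centralizers. The average of $\pi(\xi)$ over the powers of $A$ has norm at least
$\Delta_N(\xi)\gg N^{-1/3}$. It commutes with $\rho(A)$, so the numerical radius
argument above applies.\EProof

\medskip
For $g=1$ put $f^\#(\nu)=\sum_{Q(\xi)=\nu}\hat f(\xi)$. The first assertion
below is Conjecture 1 of \cite{KR2}; the signs that appear there are absorbed in
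our $\pi$.

\begin{theorem}[Distribution and best constant]\label{dist}
Let $g=1$, let $A$ be hyperbolic, and let $f\in C^\infty(\T)$ be real. For each
odd prime $p$ choose an orthonormal basis $\varphi_1,\dots,\varphi_p$ of Hecke
eigenvectors. As $p\to\infty$, the distribution of the numbers
$\sqrt p\,(\langle\varphi_j|\pi(f)\varphi_j\rangle-\int f)$ tends to that of
$\sum_{\nu\ne0}f^\#(\nu)\Tr U_\nu$, where the $U_\nu$ are independent and Haar
distributed in $\mathrm{SU}(2)$. Moreover,
\[
\lim_{p\to\infty}\sqrt p\,\Delta_p(f)=2\sum_{\nu\neq0}|f^\#(\nu)|.
\]
\end{theorem}

\section{Proof of the Optimal Rate Theorem}

Write $\tau$ as a product of roots of unity of prime power order. By the Chinese
remainder theorem, $\pi(\xi)$ and $\Av(\xi)$ are then tensor products over the
prime powers exactly dividing $N$, and norms multiply. So we may work with
$N=p^k$, provided that $\tau$ in \eqref{weyl} is allowed to be \emph{any} root
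of unity of order $N'$.

\begin{theorem}[Optimal rate, local form]\label{local}
Let $\xi\ne0$. The following hold uniformly in $k\ge1$ and $\tau$.
\begin{enumerate}
\item If $p\nmid M$, then $\Delta_{p^k}(\xi)=E_pR(p^k)\prod_{v|p}\kappa_v$,
where $\frac45\le\kappa_v\le2$, and $\kappa_v=1$ if $3\mid k$.
\item If $p\mid M$, then $\Delta_{p^k}(\xi)\le|M|_p^{-C}R(p^k)$, with $C$
independent of $p$ and $\xi$.
\item If $\xi\in2\Lambda_p$, then $\Delta_{p^k}(\xi)\gg_{p,\xi}R(p^k)$.
\end{enumerate}
\end{theorem}

\head{Deduction of Theorem \ref{main}.} At a good prime $q_v\ge5$, so
$\Delta_{p^k}(\xi)/R(p^k)$ lies between $2^{-g}$ and $3^g$. With parts 2 and 3
this gives the first lower bound, and also
$\Delta_N(\xi)\le M^C3^{gs(N)}R(N)$.

We always have $R(p^k)\le p^{-gk/3}$. Equality holds if $3\mid k$, and otherwise
$3^gR(p^k)\le(3p^{-1/6})^gp^{-gk/3}$. Hence
\[
\Delta_N(\xi)\ll M^CN^{-g/3}\prod_{p\mid N,\ p\nmid d}\max(1,E_p).
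\]
For $p\nmid d$, the places $v$ with $q_v=p$ correspond to the pairs of
eigenvalues preserved by a Frobenius element $\sigma_p$, and $\varepsilon_v=1$
exactly when the pair is fixed pointwise. Thus
$\log E_p=\varepsilon(\sigma_p)/p+O(p^{-2})$. The Chebotarev theorem, in the form
of Mertens, gives
\[
\sum_{p\le y,\ p\nmid d}\frac{\max(\varepsilon(\sigma_p),0)}p
=\theta\log\log y+O(1).
\]
The prime factors of $N$ exceeding $\log N$ have bounded reciprocal sum, so the
product above is $O((\log\log3N)^\theta)$. Since $M\ll|\xi|^{2g}$, we can sum
both upper bounds against $|\hat f(\xi)|$.

Finally, let $N=\prod p^3$, over the good $p\le y$ with
$\varepsilon(\sigma_p)>0$. Then $\log N\ll y$ and
$\Delta_N(\xi)=N^{-g/3}\prod E_p\gg_\xi N^{-g/3}(\log y)^\theta$. This is the
second lower bound.\EProof

\head{Analytic statement.} Let $L$ be a finite extension of $\Q_p$, with
integers $\OO$ and residue field $\F_q$. Normalize the absolute value and the
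measure so that a uniformizer has absolute value $1/q$ and $\OO$ has volume $1$.
An additive character $\psi$ has \emph{frequency} $\lambda\in q^\Z$ if the
largest fractional ideal in its kernel is $\{|x|\le1/\lambda\}$. Let
$\OO\langle t\rangle$ be the ring of power series over $\OO$ whose coefficients
tend to zero. Put
\[
w(k)=q^{-(k-\lfloor k/3\rfloor)/2},\qquad\text{so that}\qquad
w(-1)=w(0)=1,\quad w(k)=q^{-1}w(k-3).
\]

\begin{lemma}[Fold Lemma]\label{fold}
Let $\gamma\in t^2+4p^2\OO\langle t\rangle$, let $x_0\in L$, and let $\psi$ have
frequency $\lambda$. Let $\KK$ be the operator on $L^2(x_0+\OO)$ with kernel
$\psi\big((x+y)\gamma(y-x)\big)$.
\begin{enumerate}
\item If $|4x_0|>1$, then $\|\KK\|\le(\lambda|4x_0|)^{-1/2}$.
\item In all cases $\|\KK\|\le5q\,|2|^{-3/2}\lambda^{-1/3}$.
\item Suppose that $p\ge5$, $L$ is unramified, $x_0=0$ and $\lambda=q^k$ with
$k\ge-1$. Then $w(k)\le\|\KK\|\le2w(k)$, and $\|\KK\|=w(k)$ if $3\mid k$.
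\end{enumerate}
\end{lemma}

We first derive Theorem \ref{local} from the lemma. Choose a character $\psi_0$
of $\Q_p$ with $\psi_0(1)=\tau$. It has frequency $N'$. For $v\mid p$ put
$\psi_v(a)=\psi_0(2\Tr_{F_v/\Q_p}(Q(\xi)a))$. Let $h(t)=\sqrt{1+Dt^2}-1$,
defined by the binomial series. Since $2^{2j-1}\binom{1/2}{j}\in\Z$ for $j\ge1$,
we have
\begin{equation}\label{h}
h(p^et)=\tfrac12Dp^{2e}\gamma(t),\qquad \gamma\in t^2+4p^2\OO_v\langle t\rangle,
\end{equation}
for $e\ge1$ if $p$ is odd, and for $e\ge3$ if $p=2$.

\head{Proof of Theorem \ref{local}, part 1.}\textbf{Step 1. Reduction to a
conic.} The map $\iota$ sends $\OO_p^2$ into $\Lambda_p$. It is onto, because
the form \eqref{form} is unimodular on $\OO_p^2$. Hence
\[
T_p=\{a+bX:\ a,b\in\OO_p,\ a^2-Db^2=1\},
\]
and the orbit of $\xi$ corresponds to the conic $\mathcal C:\ n_2^2-Dn_1^2=1$.
By Stone--von Neumann, $\pi\circ\iota$ is the tensor product over $v\mid p$ of
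the systems
\begin{equation}\label{schr}
W(n)\varphi(x)=\psi_v\big(n_2(2x+n_1)\big)\varphi(x+n_1)
\end{equation}
on $L^2(\OO_v/p^k)$. Fix $v$ and drop it from the notation. The character $\psi$
has frequency $q^k$, and $\mathcal C(\OO/p^k)$ has $q^k(1-\varepsilon/q)$ points.
As $\prod_vq_v=p^g$, it suffices to show that
\[
S=q^{-k}\sum_{n\in\mathcal C(\OO/p^k)}W(n)
\]
has norm $\kappa w(k)$, with $\kappa$ as in the statement.

\head{Step 2. The case $k=1$.} Here we follow \cite{GH,Ke1}. Let $\rho$ be the
Weil representation of $\SL_2(\F_q)$, let $T$ be the group of elements $a+bX$ of
norm one over $\F_q$, and let $\chi_2$ be its quadratic character. The character
formula \cite{Ge} gives $\Tr\rho(B)=\varepsilon\chi_2(B)$ for $1\ne B\in T$.
Thus $\chi_2$ has multiplicity $1+\varepsilon$, and every other character has
multiplicity one.

For $B=a+bX\ne1$ put $x(B)=b/(a-1)$. This maps $T\setminus\{1\}$ bijectively onto
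$\{x:Dx^2\neq1\}$. Let $o=(0,1)$ and $m=(B-1)^{-1}o=(x(B)/2,-1/2)$. Then
\[
\Tr\rho(B)=\Tr\big(W(-m)\rho(B)W(m)\big)=\psi(-x(B)/2)\Tr\big(W(o)\rho(B)\big).
\]
Also $\Tr W(o)=0$. So the trace of $qS$ on the $\chi_2\chi^{-1}$-eigenspace is
$\varepsilon a_\chi$, where
\begin{equation}\label{achi}
a_\chi=\sum_{B\ne1}\chi(B)\psi(x(B)/2),\qquad |a_\chi|\le2\sqrt q .
\end{equation}
The inequality is Weil's bound. Indeed, the associated rank one sheaf lives on
$\mathbb P^1$ minus three points, is tame at two of them and has Swan conductor
one at the third. Its only compactly supported cohomology is therefore a
two-dimensional $H^1_c$.

The operator $qS$ is self-adjoint, and $\Tr((qS)^2)=q|T|$. Hence
$\|qS\|^2\ge q-1$, which gives $\kappa\ge4/5$. For the upper bound it remains to
treat the two eigenvalues $\mu_1,\mu_2$ of $qS$ on the $\chi_2$-eigenspace when
$\varepsilon=1$. Since $\sum_\chi|a_\chi|^2=(q-1)(q-2)$ and $|a_1|\le2$,
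\[
\mu_1^2+\mu_2^2=q(q-1)-(q-1)(q-2)+|a_1|^2\le2q+2\le4q .
\]
Thus $\kappa\le2$.

\head{Step 3. Blocks, for $k\ge2$.} The map $n\mapsto W(p^{k-1}n)$ is now a
representation of $\F_q^2$. For $z\in\F_q^2$ let $\HH^z$ be its eigenspace with
character $n\mapsto\psi(p^{k-1}[n,z])$. Write
$S=\sum_{\eta\in\mathcal C(\F_q)}S_\eta$, grouping the points by their
reductions. Then $S_\eta$ maps $\HH^z$ to $\HH^{z+2\eta}$. Put
$\langle z,\eta\rangle=z_2\eta_2-Dz_1\eta_1$. We claim that the block
$S_\eta|\HH^z$
\begin{enumerate}
\item[(a)] vanishes unless $\langle z,\eta\rangle=-1$;
\item[(b)] has norm at most $q^{-k/2}$ if $z\ne-\eta$;
\item[(c)] has norm in $[w(k),2w(k)]$ if $z=-\eta$, the norm being $w(k)$ when
$3\mid k$.
\end{enumerate}
The norm one group preserves both bilinear forms and is transitive on
$\mathcal C(\F_q)$. By equivariance we may assume that $\eta=o$, so that
$S_o=\int_{p\OO}W(t,1+h(t))\,dt$.

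For $t\in p\OO$ and $b\in\OO$ we have $h(t+p^{k-1}b)\equiv h(t)\pmod{p^k}$.
Therefore $S_oW(p^{k-1}b,0)=\psi(-p^{k-1}b)S_o$. On $\HH^z$ the operator
$W(p^{k-1}b,0)$ is the scalar $\psi(p^{k-1}bz_2)$. So the block vanishes unless
$z_2=-1$, which is (a).

For fixed $z_1$, the space $\bigoplus_{z_2}\HH^z$ consists of the functions
supported on $a+p\OO$, where $a\equiv-z_1/2$. By (a), the norm of $S_o$ on this
space is the norm of the block with $z_2=-1$. The kernel of $S_o$ there is
\[
\psi(x)\psi(y)\,\psi\big((x+y)h(y-x)\big).
\]
It is $p^k$-periodic, so we may compute the norm on $L^2(a+p\OO)$. Discard the
first two factors and rescale both variables by $p$. By \eqref{h} we obtain
$q^{-1}\KK$, with $x_0=a/p$ and frequency $q^{k-3}$. If $z_1\ne0$, part 1 of the
Fold Lemma gives the bound $q^{-1}(q^{k-2})^{-1/2}=q^{-k/2}$, which is (b). If
$z_1=0$, take $a=0$; then part 3 gives (c).

\head{Step 4. Assembling the blocks.} A non-zero block with source $\HH^z$ has
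$\eta$ on the line $\langle z,\eta\rangle=-1$. A non-zero block with target
$\HH^{z'}$ has $\eta$ on the line $\langle z',\eta\rangle=1$. A line meets the
smooth conic at most twice, so each row and each column of $S$ contains at most
two non-zero blocks. For a block of type (c) we have $z=-\eta$ and $z'=\eta$, and
both lines are the tangent at $\eta$. Such a block is therefore alone in its row
and its column. By Schur's test, the remaining blocks form an operator of norm at
most $2q^{-k/2}$. This number equals $2w(2)$ for $k=2$, and is at most $w(k)$ for
$k\ge3$ because $q\geq5$. The assertion now follows from (c).\EProof

\head{Proof of Theorem \ref{local}, part 2.}\textbf{Step 1. Restriction to an
arc.} Choose $e$ such that \eqref{h} holds, $I=p^e\OO_p\subset\Z_p[A]$, and
\[
B(t)=1+h(t)+tX\in T_p\qquad\text{for all }t\in I .
\]
For $p\nmid d$ we take $e=1$, so $e$ is bounded independently of $p$ and $\xi$.
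By invariance of Haar measure, $\Av(\xi)$ is an average of unitary conjugates of
the mean of $\pi(B(t)\xi)$ over $t\in I$. It suffices to bound this mean.

For $n\in I^2$ put $W(n)=\tau^{-\omega(\xi,\iota n)}\pi(\iota n)$. Then
\[
\pi(B(t)\xi)=\pi(\xi)W(t,h(t)),\qquad
W(m)W(n)=\prod_v\psi_v([m_v,n_v])\;W(m+n).
\]
Write $I=\prod I_v$, and let $S_v$ be the mean of $W(t,h(t))$ over $t\in I_v$.
The mean over $I$ is the product of the $S_v$, so
$\Delta_{p^k}(\xi)\le\prod_v\|S_v\|$.

\head{Step 2. Transfer to an integral operator.} To bound $S_v$ we may restrict
to a subspace that is irreducible under $W(I_v^2)$. In it choose a common
eigenvector $u$ of the operators $W(0,b)$, $b\in I_v$. Its character is
$b\mapsto\psi_v(2bx_1)$ for some $x_1\in F_v$. Define
\[
(J\varphi)(x)=\langle u\,|\,W(x-x_1,0)\varphi\rangle,\qquad x\in x_1+I_v .
\]
The identity $W(s,0)W(n)=\psi_v(n_2(2s+n_1))W(0,n_2)W(s+n_1,0)$ shows that $J$
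intertwines $W$ with the operators \eqref{schr} on $L^2(x_1+I_v)$. It is
non-zero, so by Schur's lemma it is a multiple of an isometry. After rescaling by
$p^e$, \eqref{h} gives $\|S_v\|\le\|\KK\|$, where $\KK$ is formed with the
character $a\mapsto\psi_v(Dp^{3e}a/2)$.

This character has frequency
$\lambda_v=|N'|_v^{-1}\,|\mathfrak d_vQ(\xi)Dp^{3e}|_v$, where $\mathfrak d_v$
generates the different. Hence $\prod_v\lambda_v\ge p^{g(k-3e)}|M|_p$. Part 2 of
the Fold Lemma yields
\[
\Delta_{p^k}(\xi)\le(15p^{1+e})^g\,|M|_p^{-1/3}\,p^{-gk/3}.
\]
This is enough, since $p^{-gk/3}\le p^{g/3}R(p^k)$ and
$2\le p\le|M|_p^{-1}$.\EProof

\head{Proof of Theorem \ref{local}, part 3.} Write $\xi=2\xi_0$ with
$\xi_0\in\Lambda_p$. Since $\pi(-\xi_0)\pi(\eta)\pi(-\xi_0)=\pi(\eta-\xi)$, the
number $\Delta_{p^k}(\xi)$ is the norm of $Z=\int_{T_p}\pi(B\xi-\xi)\,dB$. Put
$j=\lceil k/3\rceil+j_0$ and
\[
\Lambda'=\iota(p^j\OO_p\times p^{2j-1}\OO_p)+p^k\Lambda_p .
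\]
Take $j_0\ge e$ large in terms of $p$ and $\xi$. Then the first summand lies in
$p\Lambda_p$, and \eqref{form} gives
$\omega(\Lambda',\Lambda')\subset p^{k+1}\Z_p$. So $\pi$ restricts to a genuine
representation of $\Lambda'/p^k\Lambda_p$. Its character vanishes away from zero,
so it has a non-zero fixed vector.

The pairing $\tau^{2\omega}$ is perfect on $\Lambda/p^k\Lambda$. Average the
conjugates $\pi(m)Z\pi(m)^{-1}$ over the annihilator of $\Lambda'$. This does not
increase the norm, and it deletes exactly the terms with
$B\xi-\xi\notin\Lambda'$. Applying the result to the fixed vector, we get
\[
\|Z\|\ge\operatorname{vol}\{B\in T_p:\ B\xi-\xi\in\Lambda'\}.
\]
By \eqref{h} this set contains $B(t)$ for all $t\in p^j\OO_p$. The invariant form
on each conic is $dt/(1+h(t))$, so Haar measure on $B(I)$ is a constant multiple
of $dt$. The volume is therefore
$\gg p^{-gj}\gg p^{-gk/3}\ge R(p^k)$.\EProof

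\head{Proof of the Fold Lemma.}\textbf{Step 1. Non-degenerate phases.} For a
function $\Phi$ on a product of two balls of radius $r$, put
\[
\Phi^{[2]}=\frac{\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')}{(x-x')(y-y')}.
\]
\emph{If $|\Phi^{[2]}|$ is a constant $\mu>0$, then the operator $P$ with kernel
$\psi(\Phi)$ has norm at most $(\lambda\mu)^{-1/2}$.}

Indeed, for $y\ne y'$ the map $x\mapsto\Phi(x,y)-\Phi(x,y')$ multiplies all
distances by $\mu|y-y'|$. Counting sub-balls, we see that it carries the uniform
measure to the uniform measure on a ball of radius $r\mu|y-y'|$. Hence the kernel
of $P^*P$ vanishes unless $|y-y'|\le(\lambda\mu r)^{-1}$. That kernel is bounded
by $r$, so Schur's test gives $\|P^*P\|\le(\lambda\mu)^{-1}$.

\head{Step 2. Parts 1 and 2.} Let $\Phi=(x+y)\gamma(y-x)$. For
$a,b\in x_0+\OO$ expand
\[
\Phi(a+x,b+y)=(a+b+x+y)\sum_i\gamma_i(y-x)^i .
\]
Here all $\gamma_i$ lie in $\OO$, $\gamma_2$ is a unit, and
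$\gamma_i\in4p^2\OO$ for $i\ge3$. The coefficient of $xy$ is $-2\gamma_2(a+b)$.
For $|x|,|y|\le r\le1$, the other terms contribute at most
$\max(r,|4p^2(a+b)|)$ to $|\Phi^{[2]}|$. So on the balls of radius $r$ about $a$
and $b$,
\begin{equation}\label{hess}
|\Phi^{[2]}|=|2(a+b)|\qquad\text{provided that } r\le1 \text{ and } r<|2(a+b)| .
\end{equation}
Taking $a=b=x_0$ and $r=1$ proves part 1.

For part 2 we may assume that $\lambda\ge1$, since $\|\KK\|\le1$. By part 1 we
may also assume that $|4x_0|\le1$, so that $|x+y|\le|2|^{-1}$ throughout. The
region $|x+y|\le\lambda^{-1/3}$ contributes at most $\lambda^{-1/3}$, by Schur's
test. Cut each remaining region $|x+y|=s$ into at most $q/|2|$ pieces, according
to the ball of radius $r=|2|s/q$ that contains $x+y$. Each piece is an orthogonal
sum of blocks to which \eqref{hess} applies, so it has norm at most
$(\lambda|2|s)^{-1/2}$. The sum of $s^{-1/2}$ over $s\in q^\Z$ with
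$s>\lambda^{-1/3}$ is at most $4\lambda^{1/6}$. Part 2 follows.

\head{Step 3. Part 3: the induction.} Call $\Phi\in\OO\langle x,y\rangle$ a
\emph{fold} if
\[
\Phi_{xy}(x,-x)=0\qquad\text{and}\qquad
\Phi\equiv u\,xy(x+y)+\alpha(x)+\beta(y)\pmod p
\]
for a unit $u$ and polynomials $\alpha,\beta$. Our phase is a fold with $u=-1$,
because its mixed derivative is $-(x+y)\gamma''(y-x)$. We prove part 3 for all
folds, by induction on $k$.

For $k=-1$ and $k=0$ the kernel is identically $1$. For $k=1$ the kernel is
$\psi(u(x+y)^3/3)$, up to unimodular functions of $x$ and of $y$. Its non-zero
singular values are among the numbers
$q^{-1}|\sum_{z\in\F_q}\psi(uz^3/3+bz)|$, $b\in\F_q$, and its norm is the largest
of them. They have mean square $1/q$, and they are at most $2q^{-1/2}$ by Weil's
bound.

Let $k\ge2$. Write $\KK=\sum_{c\in\F_q}\KK_c$, where $\KK_c$ is the part with
$x+y\equiv c$. It is the orthogonal sum of its blocks on
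$(a+p\OO)\times(b+p\OO)$ with $a+b\equiv c$. On such a block,
\[
\Phi(x+p^{k-1}z,y)\equiv\Phi(x,y)+p^{k-1}z\big(u(c^2-a^2)+\alpha'(a)\big)
\pmod{p^k}\qquad(z\in\OO).
\]
So translations by $p^{k-1}\OO$ act on the range of the block through a
character which, for given $a$, determines $c^2$. It follows that
$\KK_c^*\KK_{c'}=0$ unless $c'=\pm c$. By symmetry the same holds for
$\KK_c\KK_{c'}^*$. Hence
\[
\|\KK\|=\max\Big(\|\KK_0\|,\ \max_{c\ne0}\|\KK_c+\KK_{-c}\|\Big).
\]
For $c\ne0$ we have $\Phi^{[2]}\equiv2uc\pmod p$ on every block. By Step 1,
$\|\KK_c+\KK_{-c}\|\le2q^{-k/2}$. This is $2w(2)$ if $k=2$, and at most $w(k)$ if
$k\ge3$.

For a block of $\KK_0$, separate the mixed monomials in the Taylor expansion:
\[
\Phi(a+px,-a+py)=\alpha_1(x)+\beta_1(y)+p^3\Phi_1(x,y).
\]
The coefficient of $xy$ vanishes because $\Phi_{xy}(a,-a)=0$. So $\Phi_1$ is
integral and is congruent to $u\,xy(x+y)$ modulo $p$. Also
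$(\Phi_1)_{xy}(x,-x)=0$. Thus $\Phi_1$ is a fold. The norm of the block is
$q^{-1}$ times the norm of the operator with phase $\Phi_1$ and frequency
$q^{k-3}$. Since $q^{-1}w(k-3)=w(k)$, the induction is complete.\EProof

\section{Proof of the Distribution Conjecture}

Now $g=1$ and $N=p\nmid d$. Let $\mathbb T$ be the torus $a^2-Db^2=1$ over
$\F_p$. The group $T=\mathbb T(\F_p)=T_A(p)$ has order $p-\varepsilon$. In this
section $\psi(y)=\tau^y$. For $\nu\in\F_p^\times$ and a character $\chi$ of $T$,
put
\[
t_\nu(\chi)=-p^{-1/2}\sum_{B\in T,\ B\ne1}\chi(B)\psi(\nu x(B)).
\]
This number is real because $x(B^{-1})=-x(B)$, and it lies in $[-2,2]$ by
\eqref{achi}.

\begin{theorem}[Distribution, restated]\label{moments}
For any $\nu_1,\dots,\nu_n\in\F_p^\times$, not necessarily distinct,
\[
\frac1{|T|}\sum_\chi\prod_{i=1}^nt_{\nu_i}(\chi)=m+O_n(p^{-1/2}),\qquad
m=\mathbb E\prod_{i=1}^n\Tr U_{\nu_i},
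\]
where the $U_\nu$, $\nu\in\F_p^\times$, are independent and Haar distributed in
$\mathrm{SU}(2)$.
\end{theorem}

\head{Deduction of Theorem \ref{dist}.} If $p\nmid Q(\xi)$, then
$\sqrt p\,\Delta_p(\xi)\le2p/(p-1)$ by Theorem \ref{local}. If $\xi\ne0$ and
$p\mid Q(\xi)$, then $\sqrt p\ll|\xi|$. So $\sqrt p\,\Delta_p(\xi)\ll|\xi|$
uniformly in $p$, and we may assume that $f$ is a trigonometric polynomial. For
large $p$ the relevant values of $Q$ are distinct and non-zero modulo $p$.

Apart from at most two, the basis vectors span the $\chi_2\chi^{-1}$-eigenlines
with $\chi\ne1$. For such a vector $\varphi$, the computation leading to
\eqref{achi} gives
\[
\sqrt p\,\Big(\langle\varphi|\pi(f)\varphi\rangle-\int f\Big)
=-\frac{\varepsilon p}{p-\varepsilon}\sum_{\nu\ne0}f^\#(\nu)\,t_\nu(\chi).
\]
The method of moments gives the limit law. The sign $-\varepsilon$ is harmless
because that law is symmetric.

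The support of the law contains $2\sum|f^\#(\nu)|$, so
$\liminf\sqrt p\,\Delta_p(f)$ is at least this number. On the other hand, $T$ is
transitive on each non-zero level set of $Q$ modulo $p$. Thus $\Av(\xi)$ depends
only on $Q(\xi)$, and
$\sqrt p\,\Delta_p(f)\le\frac{2p}{p-1}\sum|f^\#(\nu)|$.\EProof

\head{Geometrization.} Let $\NN_\nu$ be the extension by zero to $\mathbb T$ of
$\LL_{\psi(\nu x)}(1/2)[1]$ on $\mathbb T\setminus\{1\}$. The Artin--Schreier
sheaf is ramified at $1$, so $\NN_\nu$ is a geometrically simple perverse sheaf.
It has weight zero. Let $*$ denote convolution with compact supports, let
$\delta_z$ be the skyscraper sheaf at $z$, and put
\[
\GG=\NN_{\nu_1}*\dots*\NN_{\nu_n}.
\]
By orthogonality of characters and the trace formula, the moment in Theorem
\ref{moments} is the alternating trace of Frobenius on the stalk $\GG_1$.
Explicitly,
\[
H^i(\GG_1)=H_c^{n+i}\Big(V_{\overline\F_p},\
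\LL_{\psi(\sum\nu_jx(B_j))}\Big)(n/2),\qquad
V=\{B_1\cdots B_n=1,\ B_j\ne1\}.
\]

\begin{lemma}[Main Term Lemma]\label{top}
The space $H^i(\GG_1)$ vanishes for $i\ne-1,0$. The space $H^0(\GG_1)$ has
dimension $m$, and Frobenius acts on it as the identity.
\end{lemma}

The lemma implies Theorem \ref{moments}. By Deligne \cite{De}, the eigenvalues of
Frobenius on $H^{-1}(\GG_1)$ have absolute value at most $p^{-1/2}$. By
\cite[Theorem 12]{Ka2}, the compactly supported Betti numbers of an affine
variety with coefficients in $\LL_{\psi(P)}$ are bounded in terms of the number of
variables, the number of equations, and the degrees of the equations and of the
polynomial $P$. Using the coordinates $a_j$, $b_j$, $(a_j-1)^{-1}$ on $V$, we get
$\dim H^{-1}(\GG_1)\ll_n1$.

\head{Proof of the Main Term Lemma.}\textbf{Step 1. Results quoted.} Over
$\overline\F_p$ the coordinate $z=a+b\sqrt D$ identifies $\mathbb T$ with
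$\mathbb G_m$, and $x=D^{-1/2}(z+1)/(z-1)$. We use three facts about perverse
sheaves on $\mathbb G_m$ over $\overline\F_p$.
\begin{enumerate}
\item[(i)] Convolution with a perverse sheaf that has no shifted Kummer sheaf as
a subobject or quotient preserves perversity. The quotient of the category of
perverse sheaves by those of Euler characteristic zero is neutral Tannakian. Its
tensor product is induced by convolution, and its unit is $\delta_1$
(\cite{GL}, \cite[Chapters 2, 3]{Ka1}).
\item[(ii)] In this quotient, every one-dimensional object of finite order is
some $\delta_z$ (\cite[\S8]{GL}; see also \cite[Chapter 8]{Ka1}).
\item[(iii)] For $p$ odd and $c\ne0$, the extension by zero of
$\LL_{\psi(c(z+1)/(z-1))}[1]$ has dimension two and Tannakian group $\SL_2$
(\cite[Chapter 14]{Ka1}, the example of Rudnick).
\end{enumerate}
By (i), $\GG$ is perverse. Its stalks therefore lie in degrees $-1$ and $0$.

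\head{Step 2. Independence.} This is the Goursat--Kolchin--Ribet argument, as in
\cite[Chapter 13]{Ka1}. Let $\Gamma$ be the geometric Tannakian group of
$\bigoplus\NN_\nu$, where $\nu$ runs over the distinct values among the $\nu_i$.
By (iii), $\Gamma$ is a subgroup of $\prod_\nu\SL_2$ that maps onto each factor.
Such a subgroup is the whole product if it maps onto each pair of factors.

Suppose that this fails for a pair $\nu\ne\nu'$. Every automorphism of
$\mathrm{PGL}_2$ is inner, so by Goursat's lemma the two standard representations
differ by a character of $\Gamma$ of order at most two. By (ii), $\NN_{\nu'}$ is
isomorphic in the quotient category to a translate of $\NN_\nu$. Both are simple
and non-zero in the quotient, so they are isomorphic as perverse sheaves. Each
$\NN_\nu$ has $1$ as its only singular point in $\mathbb G_m$, so the translation
is trivial. Then $\LL_{\psi((\nu-\nu')x)}$ is geometrically trivial, which is
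false. Hence $\Gamma=\prod_\nu\SL_2$.

\head{Step 3. Descent to $\F_p$.} By adjunction, the dual of $H^0(\GG_1)$ is the
geometric $\Hom(\GG,\delta_1)$, compatibly with Frobenius. A non-zero morphism to
$\delta_1$ is surjective, so it stays non-zero in the quotient category. Hence
$\Hom(\GG,\delta_1)$ injects into the space $\mathrm{Inv}$ of $\Gamma$-invariant
linear forms on the tensor product of the $n$ standard representations. By Step
2, $\dim\mathrm{Inv}=m$.

We now produce enough morphisms that are defined over $\F_p$, whether or not
$\mathbb T$ is split. Since $x(B)+x(B^{-1})=0$,
\[
H^0\big((\NN_\nu*\NN_\nu)_1\big)
=H^2_c\big((\mathbb T\setminus\{1\})_{\overline\F_p},\overline\Q_\ell\big)(1)
=\overline\Q_\ell ,
\]
with trivial Frobenius action. This gives a non-zero morphism
$c_\nu:\NN_\nu*\NN_\nu\to\delta_1$ over $\F_p$. In the Tannakian category it is a
non-zero multiple of the determinant form.

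Consider a partition of $\{1,\dots,n\}$ into pairs $\{i,j\}$ with $\nu_i=\nu_j$.
Permuting the factors of $\GG$ and convolving the morphisms $c_\nu$ gives a
morphism $\GG\to\delta_1$ over $\F_p$. By the first fundamental theorem of
invariant theory for $\SL_2$, the images of these morphisms span $\mathrm{Inv}$.
So $\Hom(\GG,\delta_1)$ has dimension $m$ and is spanned by vectors fixed by
Frobenius.\EProof

\begin{thebibliography}{FFK}\small
\bibitem[BS1]{BS1} S. Bhakta and I. E. Shparlinski, On quantum ergodicity for
higher dimensional cat maps modulo prime powers. arXiv:2507.00325.
\bibitem[BS2]{BS2} S. Bhakta and I. E. Shparlinski, On the equidistribution of
eigenfunctions of higher dimensional cat maps modulo prime powers.
arXiv:2611.13720.
\bibitem[DGI]{DGI} M. Degli Esposti, S. Graffi and S. Isola, Classical limit of
the quantized hyperbolic toral automorphisms. \emph{Comm. Math. Phys.} 167
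(1995).
\bibitem[De]{De} P. Deligne, La conjecture de Weil II. \emph{Publ. Math. IH\'ES}
52 (1980).
\bibitem[FFK]{FFK} A. Forey, J. Fres\'an and E. Kowalski, Arithmetic Fourier
transforms over finite fields: generic vanishing, convolution, and
equidistribution. arXiv preprint (2021).
\bibitem[GL]{GL} O. Gabber and F. Loeser, Faisceaux pervers $\ell$-adiques sur un
tore. \emph{Duke Math. J.} 83 (1996).
\bibitem[Ge]{Ge} P. G\'erardin, Weil representations associated to finite fields.
\emph{J. Algebra} 46 (1977).
\bibitem[GH]{GH} S. Gurevich and R. Hadani, Proof of the Kurlberg--Rudnick rate
conjecture. \emph{C. R. Math. Acad. Sci. Paris} 342 (2006).
\bibitem[HB]{HB} J. H. Hannay and M. V. Berry, Quantization of linear maps on a
torus. \emph{Physica D} 1 (1980).
\bibitem[Ho]{Ho} L. H\"ormander, Oscillatory integrals and multipliers on $FL^p$.
\emph{Ark. Mat.} 11 (1973).
\bibitem[Ka1]{Ka1} N. M. Katz, \emph{Convolution and Equidistribution: Sato--Tate
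Theorems for Finite-Field Mellin Transforms}. Princeton University Press, 2012.
\bibitem[Ka2]{Ka2} N. M. Katz, Sums of Betti numbers in arbitrary characteristic.
\emph{Finite Fields Appl.} 7 (2001).
\bibitem[Ke1]{Ke1} D. Kelmer, Arithmetic quantum unique ergodicity for symplectic
linear maps of the multidimensional torus. \emph{Ann. of Math.} 171 (2010).
\bibitem[Ke2]{Ke2} D. Kelmer, On matrix elements for the quantized cat map modulo
prime powers. \emph{Ann. Henri Poincar\'e} 9 (2008).
\bibitem[KR1]{KR1} P. Kurlberg and Z. Rudnick, Hecke theory and equidistribution
for the quantization of linear maps of the torus. \emph{Duke Math. J.} 103
(2000).
\bibitem[KR2]{KR2} P. Kurlberg and Z. Rudnick, On the distribution of matrix
elements for the quantum cat map. \emph{Ann. of Math.} 161 (2005).
\bibitem[PS]{PS} Y. Pan and C. D. Sogge, Oscillatory integrals associated to
folding canonical relations. \emph{Colloq. Math.} 60/61 (1990).
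\end{thebibliography}
\end{document}
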